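\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,float}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\B}{\mathcal B}

\title[Determinantal varieties and quasitraces]{Determinantal Varieties and Quasitraces on Tracial Completions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a simple, separable, unital AH algebra whose uniform tracial completion carries a quasitrace that is not a trace. Kaplansky's quasitrace conjecture therefore fails even for amenable factorial tracially complete C$^*$-algebras. The example has quadratic dimension growth, and no slower rate is possible. For norm ultrapowers the threshold is linear: every faster rate allows a nonlinear quasitrace, even in the presence of uniform property $\Gamma$. The obstruction combines a fixed point theorem with a dimension count on a determinantal variety, and an Euler class calculation carries it to the simple limit.
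\end{abstract}

\maketitle

\section{Introduction}

Murray and von Neumann obtained the trace on a $\mathrm{II}_1$ factor from its dimension function. The hard part was additivity on elements that do not commute \cite{MvN}. Kaplansky's problem on AW$^*$-factors \cite{Kap} asks, in the form given to it by Blackadar and Handelman \cite{BH}, whether such additivity is automatic: is every quasitrace on a C$^*$-algebra a trace? Haagerup proved that it is when the algebra is exact \cite{Haa}. A general counterexample was obtained by OpenAI in September 2026 \cite{OAI}; see also \cite{Expo}.

Haagerup's theorem covers every nuclear C$^*$-algebra $A$. It does not cover the two algebras in which much of the structure theory of $A$ is carried out, the norm ultrapower $A_\omega$ and the uniform tracial completion $A^u$. The second is the C$^*$-algebraic counterpart of an injective finite von Neumann algebra \cite{CCEGSTW}. When $A$ has uniform property $\Gamma$, the analogy is close enough that every quasitrace on $A^u$ comes from a trace on $A$. Toms has shown that a simple nuclear algebra can fail to have uniform property $\Gamma$, by finding inequivalent projections with equal traces in $A^u$ \cite{Toms}. We show that the additivity theorem of Murray and von Neumann can fail there as well.

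\begin{theorem}\label{main}
There are a simple, separable, unital, infinite-dimensional AH algebra $A$, a quasitrace $\sigma$ on $A^u$, and an element $P\in M_5(A^u)$ such that
\[
0\le P\le 1,\qquad P_{11}+\dots+P_{55}\le 1,\qquad \sigma(P)\ge 2.
\]
In particular, $\sigma$ is not a trace.
\end{theorem}

The traces form a closed convex subset of the compact convex set of quasitraces, so some extreme quasitrace on $A^u$ is nonlinear. Its AW$^*$-completion is a finite factor \cite[Section 4]{Haa} whose unique quasitrace is nonlinear. Hence $A^u$ maps unitally into a $\mathrm{II}_1$ AW$^*$-factor with no tracial state, although $A$ generates the hyperfinite factor in each of its own extreme traces.

We also determine how fast the dimension must grow for this to happen. An approximately homogeneous (AH) presentation is a unital inductive system
\begin{equation}
A=\lim(A_i,\phi_i),\qquad A_i=\Gamma(X_i,\operatorname{End}E_i),
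\end{equation}
where $E_i$ is a Hermitian vector bundle of rank $r_i$ over a compact metrizable space $X_i$. It has \emph{at most linear} growth if $\liminf\dim(X_i)/r_i<\infty$, and \emph{subquadratic} growth if $\liminf\dim(X_i)/r_i^2=0$.

\begin{theorem}\label{thresholds}
The following hold for simple, unital, infinite-dimensional AH algebras.
\begin{enumerate}
\item If $A$ has a presentation of subquadratic growth, then every quasitrace on $A^u$ is a trace. The algebra of Theorem~\ref{main} has a presentation with $\dim(X_i)/r_i^2\to2$.
\item If $A$ has a presentation of at most linear growth, then every quasitrace on $A_\omega$ is a trace. For every $g:\mathbb N\to(0,\infty)$ tending to infinity there is an $A$ with uniform property $\Gamma$, and with $\dim(X_i)\le r_i\,g(r_i)$ for $i\ge2$, such that $A_\omega$ carries a quasitrace that is not a trace.
\end{enumerate}
\end{theorem}

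\noindent
The two positive statements are short deductions from known results, chiefly those of Kessinger and Toms \cite{KT}, Evington and Tikuisis \cite{ET}, and Toms \cite{TomsCMP}. The examples are the new content. Together they give the following picture.

\vspace{2mm}
\begin{center}
{\bf Haagerup's theorem passes to ultrapowers up to linear growth, and\\ to tracial completions below quadratic growth. Both limits are sharp.}
\end{center}

\begin{figure}[H]
\centering
\begin{tabular}{l|c|c|c}
growth & at most linear & superlinear, subquadratic & quadratic\\ \hline
quasitraces on $A_\omega$ & traces & may be nonlinear & may be nonlinear\\
quasitraces on $A^u$ & traces & traces & may be nonlinear
\end{tabular}
\caption{Dimension growth and the linearity of quasitraces.}
\end{figure}

Unexpected \emph{traces} on ultrapowers are already known. Robert constructed a simple AH algebra with one trace whose ultrapower has several \cite{Rob}, and Antoine, Perera, Robert and Thiel characterized when the limit quasitraces on an ultrapower are dense \cite{APRT}. Like the latter authors, we obtain functionals from a failure of stable comparison. The difference is that our failure of comparison is incompatible with every trace on the algebra, including the unexpected ones. Our proof does not use \cite{OAI}, and it recovers the existence of a nonlinear quasitrace along the way (Remark~\ref{product}). We have not compared the two arguments in detail, and we claim no priority for that step.

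The mechanism is as follows. If $P$ satisfies the two inequalities in Theorem~\ref{main}, then every trace gives $1-P$ a value of at least $4$. We arrange that $n$ copies of $1-P$ never dominate $3n$ copies of the unit. A proposed witness $T$ to such a domination sends a vector $\xi$ to $n$ output vectors, and we try to choose $P$ so that $1-P$ annihilates all of them. The constraint on the diagonal of $P$ permits this except along at most $n$ directions. The remaining error is a matrix of low rank. It lies in a determinantal variety, so it can be made to vanish by imposing few equations on $\xi$. A fixed point theorem then selects $P$ and $\xi$ simultaneously.

Using a fixed point to defeat an arbitrary continuous section goes back to Dixmier and Douady \cite{DD}. The use of Euler classes and sparse point evaluations in simple limits is due to Villadsen \cite{Vil1,Vil2}. Our connecting maps follow Toms \cite{Toms}, who combined independent copies of the base space with distinct line bundle twists so that an obstruction survives in the uniform $2$-norm.

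Throughout, a quasitrace is a normalized $2$-quasitrace. Traces and quasitraces are extended to matrices without normalization, so that $\sigma(1_k)=k$. We write $d_\sigma$ for the associated dimension function, $\precsim$ for Cuntz subequivalence, and $W(B)$ for the Cuntz semigroup of $B$. For a matrix $a$ over $A$ put
\[
\|a\|_{2,u}=\sup_{\tau\in T(A)}\tau(a^*a)^{1/2}.
\]
The algebra $A^u$ consists of the norm-bounded $\|\cdot\|_{2,u}$-Cauchy sequences in $A$ modulo the null sequences \cite[Definition 3.19]{CCEGSTW}. We fix a free ultrafilter $\omega$ on $\mathbb N$.

Section~\ref{euler} contains the fixed point theorem. Section~\ref{model} reduces the problem to a failure of comparison and gives the homogeneous model. Section~\ref{construction} builds the simple limit, and Section~\ref{propagation} propagates the obstruction through it. Section~\ref{completion} treats the tracial completion and Section~\ref{ultrapower} the ultrapower.

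\section{Euler classes and fixed points}\label{euler}

Cohomology has integer coefficients. The Euler class $e(F)$ of a complex vector bundle is its top Chern class. It vanishes on any open set over which $F$ has a nowhere zero section. We need the following standard combination of this fact with Brouwer's theorem.

\begin{lemma}\label{fixed}
Let $K\subset\mathbb R^q$ be compact and convex with nonempty interior. Let $F$ be a complex vector bundle over a finite CW complex $Z$ with $e(F)\ne0$. Suppose that $\varphi:K\times Z\to K$ is continuous and that $s$ is a continuous section of the pullback of $F$ to $K\times Z$. Then there is $(z,y)\in K\times Z$ with
\[
\varphi(z,y)=z\qquad\text{and}\qquad s(z,y)=0.
\]
\end{lemma}

\begin{proof}
We may assume that $0$ is an interior point of $K$. Suppose there is no solution. By compactness there is also none after replacing $\varphi$ by $t\varphi$, for some $t\in(0,1)$. The open sets
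\[
U=\{(z,y):z\ne t\varphi(z,y)\},\qquad V=\{(z,y):s(z,y)\ne0\}
\]
then cover $K\times Z$.

Pull back the generator of $H^q(\mathbb R^q,\mathbb R^q\setminus\{0\})$ along $z-t\varphi(z,y)$ to obtain $u\in H^q(K\times Z,U)$. For $0\le t'\le t$ the map $z-t'\varphi(z,y)$ has no zero on $\partial K\times Z$. Thus $u$ restricts, in $H^q(K\times Z,\partial K\times Z)$, to the pullback of a generator $u_0$ of $H^q(K,\partial K)$.

The class $e(F)$ lifts to some $\tilde e\in H^*(K\times Z,V)$. The product $u\smile\tilde e$ lies in $H^*(K\times Z,U\cup V)=0$. Its image in $H^*(K\times Z,\partial K\times Z)$ is $u_0\times e(F)$, which is nonzero by the K\"unneth theorem. This is a contradiction.
\end{proof}

\section{Forced null vectors and the initial model}\label{model}

\subsection{From comparison to quasitraces}

\begin{definition}
Let $B$ be a unital C$^*$-algebra. An element $P\in M_5(B)$ is \emph{admissible} if $0\le P\le1$ and $\sum_jP_{jj}\le1$. It is \emph{$n$-forcing} if
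\[
1_{3n}\not\precsim 1_n\otimes(1-P),
\]
that is, if $\|1-T^*(1_n\otimes(1-P))T\|$ is bounded away from zero as $T$ ranges over $M_{5n\times3n}(B)$.
\end{definition}

\begin{lemma}\label{criterion}
Suppose that $P\in M_5(B)$ is admissible and $n$-forcing for every $n$. Then $B$ has a quasitrace $\sigma$ with $\sigma(P)\ge2$, and $\sigma$ is not a trace.
\end{lemma}

\begin{proof}
We use three standard facts.
\begin{enumerate}
\item Let $x,y$ belong to a positively ordered abelian semigroup, with $x$ below a multiple of $y$. If $f(x)<1$ for every state $f$ normalized by $f(y)=1$, then $(k+1)x\le ky$ for some $k$ \cite[Proposition 2.1]{OPR}.
\item If $f$ is a state on $W(B)$ with $f([1])=1$, then $[a]\mapsto\sup_{\varepsilon>0}f([(a-\varepsilon)_+])$ is a lower semicontinuous dimension function \cite[Proposition 4.1]{Ror}.
\item The map $\sigma\mapsto d_\sigma$ is a bijection from the quasitraces on $B$ onto the lower semicontinuous dimension functions \cite[Theorem II.2.2]{BH}.
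\end{enumerate}
Put $G=1-P$. Since $\sum_jG_{jj}\ge4$ and $G_{jj}\precsim G$, we have $[1]\le5[G]$. So $[G]$ is an order unit for $W(B)$. By hypothesis there is no $k$ with $3(k+1)[1]\le k[G]$. By (1), applied to $x=3[1]$ and $y=[G]$, some state satisfies $3f([1])\ge f([G])=1$. Rescale it so that $f([1])=1$; then $f([G])\le3$.

By (2) and (3) there is a quasitrace $\sigma$ with $d_\sigma(G)\le3$. As $G$ is a contraction, $\sigma(G)\le3$. Quasitraces are linear on commutative subalgebras, so $\sigma(P)=5-\sigma(G)\ge2$. If $\sigma$ were a trace on $B$, then by (3) its extension to $M_5(B)$ would be $\Tr\otimes\,\sigma$. This would give $\sigma(P)=\sum_j\sigma(P_{jj})\le1$.
\end{proof}

\subsection{The initial determinantal model}

Let $\tr_5:\operatorname{End}(\C^5\otimes\C^d)\to\operatorname{End}(\C^d)$ be the sum of the five diagonal blocks, and set
\[
K_d=\{z\in\operatorname{End}(\C^5\otimes\C^d):0\le z\le1,\ \tr_5(z)\le1\}.
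\]
This is a compact convex set of self-adjoint matrices. It contains $\frac1{10}\cdot1$ in its interior and has dimension $25d^2$.

The next lemma chooses a point of $K_d$ in response to $n$ given vectors. The choice succeeds whenever $2nd$ equations hold. What matters is that $2nd$ is less than $3nd$, although the vectors have $5nd$ coordinates.

\begin{lemma}\label{response}
Let $d\ge4n$ and $V=\C^n\otimes\C^5\otimes\C^d$. There are continuous maps
\[
\Phi:V\to K_d,\qquad\Psi:V\to\C^{2nd}
\]
such that $\Phi(\lambda\eta)=\Phi(\eta)$ and $\Psi(\lambda\eta)=\lambda\Psi(\eta)$ for $|\lambda|=1$, and
\begin{equation}\label{small}
\Psi(\eta)=0\quad\Longrightarrow\quad\big\langle\big(1_n\otimes(1-\Phi(\eta))\big)\eta,\eta\big\rangle\le\tfrac14.
\end{equation}
\end{lemma}

\begin{proof}
Write $\eta=(\eta_1,\dots,\eta_n)$ with $\eta_l\in\C^5\otimes\C^d$. Put
\[
S=\sum_l\eta_l\eta_l^*,\qquad Q=f(S),\qquad f(t)=\min(1,nt).
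\]
Then $Q$ is a positive contraction of rank at most $n$. The matrix $S$ has at most $n$ nonzero eigenvalues, and $t(1-f(t))\le1/(4n)$. Therefore
\begin{equation}\label{Qsmall}
\sum_l\langle(1-Q)\eta_l,\eta_l\rangle=\Tr\big((1-f(S))S\big)\le\tfrac14.
\end{equation}

The matrix $Q$ need not lie in $K_d$, so we correct it. Let $R=\tr_5(Q)$. Let $h(t)=1$ for $t\le1$ and $h(t)=t^{-1/2}$ for $t\ge1$, and define
\[
\Phi(\eta)=(1_5\otimes h(R))\,Q\,(1_5\otimes h(R)).
\]
This is a positive contraction, and $\tr_5(\Phi(\eta))=h(R)Rh(R)\le1$. Thus $\Phi(\eta)\in K_d$.

Since $\Tr R=\Tr Q\le n$, at most $n$ eigenvalues of $R$ exceed $1$. Hence $1-h(R)$ has rank at most $n$. Regard
\[
\beta(\eta)=\big(1_n\otimes1_5\otimes(1-h(R))\big)\eta
\]
as a $5n\times d$ matrix. It belongs to the variety $\mathcal D$ of such matrices of rank at most $n$. This is a closed cone of complex dimension
\[
n(5n+d-n)=n(4n+d)\le2nd
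\]
\cite[Proposition 12.2]{Har}. A generic linear subspace of codimension $2nd$ therefore meets $\mathcal D$ only at the origin. Choose a linear map $\Lambda:V\to\C^{2nd}$ with such a kernel, and put $\Psi=\Lambda\circ\beta$.

Both maps are continuous. They transform as required because $S$ is unchanged when $\eta$ is multiplied by a phase. If $\Psi(\eta)=0$, then $\beta(\eta)=0$, so $1_5\otimes h(R)$ fixes every $\eta_l$. It follows that $\langle\Phi(\eta)\eta_l,\eta_l\rangle=\langle Q\eta_l,\eta_l\rangle$, and \eqref{Qsmall} gives \eqref{small}.
\end{proof}

\begin{proposition}\label{initial}
If $d\ge4n$, the admissible element $P(z)=z$ of $M_5(C(K_d,M_d))$ is $n$-forcing.
\end{proposition}

\begin{proof}
Let $T:K_d\to\operatorname{Hom}(\C^{3n}\otimes\C^d,V)$ be continuous. Let $Z=\CP^{3nd-1}$ be the space of lines in $\C^{3n}\otimes\C^d$, each represented by a unit vector $\xi$. Then $\Phi(T(z)\xi)$ defines a map $K_d\times Z\to K_d$, and $\Psi(T(z)\xi)$ defines a section of $\mathcal O(1)^{\oplus2nd}$. The Euler class of this bundle is nonzero because $2nd\le3nd-1$.

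By Lemma~\ref{fixed} there are $z$ and $\xi$ with $z=\Phi(T(z)\xi)$ and $\Psi(T(z)\xi)=0$. By \eqref{small},
\[
\big\langle T(z)^*(1_n\otimes(1-z))T(z)\xi,\xi\big\rangle\le\tfrac14.
\]
Hence $\|1-T^*(1_n\otimes(1-P))T\|\ge\frac34$.
\end{proof}

\begin{remark}\label{product}
These elements together give an admissible element over $\prod_dC(K_d,M_d)$ that is $n$-forcing for every $n$. By Lemma~\ref{criterion}, this product has a nonlinear quasitrace. By Haagerup's theorem, no single admissible element over a nuclear algebra can be $n$-forcing for every $n$. We will place one model at each stage of an inductive system and assemble them only after completing.
\end{remark}

\section{The inductive construction}\label{construction}

Put $d_1=r_1=1$ and $X_1=K_1$, and let $E_1$ be the trivial line bundle. Suppose that $X_i$ and a bundle $E_i$ of rank $r_i$ have been defined. For $j\le i$ let $\rho_{i,j}:X_i\to X_j$ be the surjection obtained by composing the projections $\pi_1$ introduced below. Fix a metric on each $X_j$.

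Choose a nonempty finite set $S_i\subset X_i$ such that $\rho_{i,j}(S_i)$ is $1/i$-dense in $X_j$ for each $j\le i$. Put $d_{i+1}=|S_i|\,r_i$. Then choose an integer $m_i$ so large that
\begin{equation}\label{sparse}
r_{i+1}:=m_ir_i+d_{i+1}\ \ge\ 25\cdot4^i\,d_{i+1}^2.
\end{equation}
In particular $d_i\to\infty$ and $m_i\to\infty$. Let $J_{i+1}$ be a positive integer, to be specified shortly, and define
\[
X_{i+1}=X_i^{m_i}\times K_{d_{i+1}}\times\CP^{J_{i+1}}.
\]
Let $\pi_1,\dots,\pi_{m_i}:X_{i+1}\to X_i$ be the coordinate projections, and let $\gamma_{i+1}$ be the pullback of $\mathcal O(1)$ from the last factor. Set
\[
E_{i+1}=\Big(\bigoplus_{a=1}^{m_i}\pi_a^*E_i\otimes\gamma_{i+1}^{\otimes a}\Big)\oplus\C^{d_{i+1}},
\]
where the last summand is trivial. Identify $\C^{d_{i+1}}$ with $\bigoplus_{x\in S_i}(E_i)_x$. With $A_i=\Gamma(X_i,\operatorname{End}E_i)$, the formula
\[
\phi_i(f)=\Big(\bigoplus_{a=1}^{m_i}\pi_a^*f\otimes1\Big)\oplus\bigoplus_{x\in S_i}f(x)
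\]
defines a unital embedding $A_i\to A_{i+1}$. Let $A$ be the limit, and regard each $A_i$ as a subalgebra of $A$.

The algebra $A$ is simple. Indeed, a nonzero $f\in A_j$ is nonzero at a point of $\rho_{i,j}(S_i)$ for all large $i$. Its image in $A_{i+1}$ then vanishes nowhere, and so is full.

The proportion of $E_{i+1}$ that comes from the projections $\pi_a$ is $\alpha_i=m_ir_i/r_{i+1}$. By \eqref{sparse} we have $\alpha_i\ge1-4^{-i}$, so
\begin{equation}\label{alpha}
\prod_{i\ge1}\alpha_i\ge\tfrac23.
\end{equation}

Define admissible elements $P_i\in M_5(A_i)$ by $P_1(z)=z$ and
\[
P_{i+1}=\Big(\bigoplus_{a=1}^{m_i}\pi_a^*P_i\otimes1\Big)\oplus z,
\]
where $z$ is the $K_{d_{i+1}}$-coordinate of $X_{i+1}$. The difference $P_{i+1}-\phi_i(P_i)$ has norm at most one and is supported on $\C^5\otimes\C^{d_{i+1}}$. Hence
\begin{equation}\label{cauchy}
\|P_{i+1}-P_i\|_{2,u}\le\Big(\frac{5d_{i+1}}{r_{i+1}}\Big)^{1/2}\le2^{-i}.
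\end{equation}

The dimensions $D_i=\dim(X_i)$ satisfy $D_1=25$ and
\[
D_{i+1}=m_iD_i+25d_{i+1}^2+2J_{i+1}.
\]
We use two choices of the $J_i$.

\smallskip
\noindent{\bf The quadratic system.} Take $J_i=r_i^2$. Then
\[
2\le\frac{D_{i+1}}{r_{i+1}^2}\le\frac1{m_i}\cdot\frac{D_i}{r_i^2}+\frac1{r_{i+1}}+2,
\]
and so $D_i/r_i^2\to2$.

\smallskip
\noindent{\bf The slow system.} Take $J_i=5i\,r_i$. Then
\[
\frac{D_{i+1}}{r_{i+1}}\le\frac{D_i}{r_i}+1+10(i+1),
\]
which gives $D_i\le25i^2r_i$. Given $g$ tending to infinity, we choose $m_i$ large enough that also $g(r_{i+1})\ge25(i+1)^2$. Then $D_i\le r_ig(r_i)$ for $i\ge2$. By \eqref{sparse} this system has subquadratic growth.

\section{Propagation of forced null vectors}\label{propagation}

Fix a stage $N$. Unwinding the recursion decomposes $E_N$ into blocks indexed by the words
\[
v=(a_{N-1},a_{N-2},\dots,a_k),\qquad1\le k\le N,\quad1\le a_j\le m_j.
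\]
We call $k$ the \emph{level} of $v$ and put $d(v)=d_k$. The empty word has level $N$. Write $w\preceq v$ if $w$ is an initial segment of $v$. In that case let $a(w,v)$ be the letter of $v$ that follows $w$, with $a(v,v)=0$.

A word $v$ of level $k$ determines the projection $\pi_{a_k}\circ\dots\circ\pi_{a_{N-1}}:X_N\to X_k$. Along it we pull back the $K_{d_k}$-coordinate, which we call $z_v$. If $k\ge2$ we also pull back $c_1(\gamma_k)$, which we call $y_v$. Then
\[
X_N=\prod_vK_{d(v)}\times Y,
\]
where $Y$ has one factor $\CP^{J_k}$ for each word of level $k\ge2$. Moreover
\begin{equation}\label{blocks}
E_N=\bigoplus_v\C^{d(v)}\otimes\ell_v,\qquad c_1(\ell_v)=\sum_{w\preceq v,\ w\ne v}a(w,v)\,y_w,
\end{equation}
for line bundles $\ell_v$ pulled back from $Y$. The element $P_N$ acts on the block $v$ as $z_v$. If $w$ has level $k$, the blocks $v$ with $w\preceq v$ have total rank $r_k$.

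For a set $\B$ of words, put $\B_w=\{b\in\B:w\preceq b\}$.

\begin{proposition}\label{propagate}
Let $i\le N$ and $d_i\ge4n$. Let $\B$ be a nonempty set of words of level $i$ such that
\begin{equation}\label{room}
5n\,r_k\,|\B_w|\le J_k\qquad\text{for every word $w$ of level }k\ge2.
\end{equation}
Let $G\in M_5(A_N)$ be an element whose compression to each block $b\in\B$ is $1-z_b$. Then for every $T\in M_{5n\times3n}(A_N)$ there are a point $x\in X_N$ and unit vectors
\[
\zeta_b\in\C^{3n}\otimes\C^{d_i}\otimes(\ell_b)_x,\qquad b\in\B,
\]
such that
\[
\big\langle T(x)^*(1_n\otimes G(x))T(x)\zeta_b,\zeta_b\big\rangle\le\tfrac14\qquad\text{for all }b\in\B.
\]
\end{proposition}

\begin{proof}
Write $d=d_i$, and let $\Phi$ and $\Psi$ be as in Lemma~\ref{response}.

\medskip
\noindent{\bf Step 1: The equations.}
Set $z_v=0$ for $v\notin\B$, and put
\[
K=\prod_{b\in\B}K_d,\qquad Z=Y\times\prod_{b\in\B}\CP^{3nd-1}.
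\]
A point of $K\times Z$ consists of a point $x\in X_N$ and, for each $b\in\B$, a line in $\C^{3n}\otimes\C^d$. Represent that line by a unit vector $\xi_b$. Let $\mathcal O_b(1)$ be the hyperplane bundle of the corresponding factor, and let $h_b$ be its first Chern class.

Let $T_{sb}$ be the component of $T$ from the block $b$ to the block $s$. Since $\ell_b\otimes\ell_b^{-1}$ is canonically trivial, $\eta_b=T_{bb}(x)\xi_b$ is a vector in $\C^n\otimes\C^5\otimes\C^d$. We impose, for each $b\in\B$,
\begin{equation}\label{equations}
z_b=\Phi(\eta_b),\qquad\Psi(\eta_b)=0,\qquad T_{sb}(x)\xi_b=0\quad\text{for all }s\ne b.
\end{equation}
The first family of equations asks for a fixed point of a continuous map $K\times Z\to K$. The other two ask for a zero of a section of
\[
F=\bigoplus_{b\in\B}\Big(\mathcal O_b(1)^{\oplus2nd}\oplus\bigoplus_{s\ne b}\big(\mathcal O_b(1)\otimes\ell_s\otimes\ell_b^{-1}\big)^{\oplus5n\,d(s)}\Big).
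\]

\medskip
\noindent{\bf Step 2: The Euler class is nonzero.}
The ring $H^*(Z)$ is the polynomial ring in the $y_w$ and the $h_b$, modulo the monomials $y_w^{J_k+1}$ ($w$ of level $k$) and $h_b^{3nd}$. The class $e(F)$ is represented by the polynomial
\begin{equation}\label{eF}
\prod_{b\in\B}\Big(h_b^{2nd}\prod_{s\ne b}\big(h_b+c_1(\ell_s)-c_1(\ell_b)\big)^{5n\,d(s)}\Big).
\end{equation}
Order monomials lexicographically. List the $y_w$ first, in order of decreasing level, and the $h_b$ last.

Let $w$ be the longest common initial segment of two distinct words $b$ and $s$. It has level at least $2$, and $a(w,s)\ne a(w,b)$. By \eqref{blocks},
\[
c_1(\ell_s)-c_1(\ell_b)=\big(a(w,s)-a(w,b)\big)y_w+\text{(terms in variables of lower level)}.
\]
So the leading term of the corresponding linear factor in \eqref{eF} is a nonzero integer multiple of $y_w$. The leading term of \eqref{eF} is therefore a nonzero integer multiple of
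\[
\prod_{b\in\B}h_b^{2nd}\prod_wy_w^{e_w},
\]
where $e_w$ is the sum of $5n\,d(s)$ over the pairs $(b,s)$, with $b\in\B$ and $s\ne b$, whose longest common initial segment is $w$. For $w$ of level $k$, such pairs have $b\in\B_w$ and $w\preceq s$. Hence
\[
e_w\le5n\,r_k\,|\B_w|\le J_k.
\]
Also $2nd\le3nd-1$. The leading monomial is thus one of the standard basis elements of $H^*(Z)$. Since all the relations are monomials, it cannot be cancelled, and $e(F)\ne0$.

\medskip
\noindent{\bf Step 3: The null vectors.}
By Lemma~\ref{fixed}, the system \eqref{equations} has a solution. Choose unit vectors $u_b\in(\ell_b)_x$ and put $\zeta_b=\xi_b\otimes u_b$. The third family of equations says that $T(x)\zeta_b=\eta_b\otimes u_b$ lies in the block $b$. The compression of $G(x)$ to that block is $1-z_b=1-\Phi(\eta_b)$. Since $\Psi(\eta_b)=0$, the conclusion follows from \eqref{small}.
\end{proof}

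\begin{remark}
Each null vector costs about $5n\,r_k$ equations at level $k$. The operator norm detects one null vector, but the $2$-norm requires a number proportional to $r_k$. This is the reason for the two thresholds in Theorem~\ref{thresholds}.
\end{remark}

\section{The uniform tracial completion}\label{completion}

\subsection{Trace survival}

Write $\tr_x$ for the normalized trace of $A_N$ at a point $x\in X_N$.

\begin{lemma}\label{survival}
For every $x\in X_N$ there is $\tau\in T(A)$ with $\tau(f)\ge\frac23\tr_x(f)$ for all positive $f\in A_N$.
\end{lemma}

\begin{proof}
Put $x_N=x$. For $k\ge N$ choose $x_{k+1}\in X_{k+1}$ with $\pi_a(x_{k+1})=x_k$ for all $a$. Then $\tr_{x_{k+1}}\circ\phi_k\ge\alpha_k\tr_{x_k}$ on positive elements. Extend each $\tr_{x_k}$ to a state on $A$. Any weak$^*$ cluster point of these states is a trace, and it satisfies the inequality by \eqref{alpha}.
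\end{proof}

\subsection{A nonlinear quasitrace}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $A$ be the limit of the quadratic system. By \eqref{cauchy} the sequence $(P_N)$ defines an element $P\in M_5(A^u)$. It is admissible because each $P_N$ is. By Lemma~\ref{criterion}, it suffices to show that $P$ is $n$-forcing for every $n$.

Fix $n$, and choose $i$ with $d_i\ge5n$. Let $N\ge i$, and let $\B$ be the set of all words of level $i$ at stage $N$. For $w$ of level $k$ we have $|\B_w|\,d_i\le r_k$. Therefore
\[
5n\,r_k\,|\B_w|\le r_k^2=J_k,
\]
which is \eqref{room}. Since $|\B|=m_i\cdots m_{N-1}$, we also have
\begin{equation}\label{count}
\frac{|\B|}{r_N}=\frac{\alpha_i\cdots\alpha_{N-1}}{r_i}\ge\frac2{3r_i}.
\end{equation}

Take any $T_N\in M_{5n\times3n}(A_N)$, and consider the self-adjoint element
\[
W=1-T_N^*\big(1_n\otimes(1-P_N)\big)T_N.
\]
Proposition~\ref{propagate}, with $G=1-P_N$, gives a point $x$ and unit vectors $\zeta_b$ with $\langle W(x)\zeta_b,\zeta_b\rangle\ge\frac34$. These vectors are orthogonal, since they lie in different blocks. Hence $\Tr(W(x)^2)\ge\frac9{16}|\B|$. By Lemma~\ref{survival} and \eqref{count},
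\begin{equation}\label{lower}
\|W\|_{2,u}^2\ge\frac23\cdot\frac9{16}\cdot\frac{|\B|}{r_N}\ge\frac1{4r_i}.
\end{equation}
This bound depends on neither $N$ nor $T_N$.

Now let $T\in M_{5n\times3n}(A^u)$. It is the $\|\cdot\|_{2,u}$-limit of a norm-bounded sequence of matrices $T_N$ over $A_N$, with $N$ running through a subsequence. Multiplication is $\|\cdot\|_{2,u}$-continuous on bounded sets, so \eqref{lower} gives
\[
\big\|1-T^*(1_n\otimes(1-P))T\big\|_{2,u}^2\ge\frac1{4r_i}.
\]
On $M_{3n}(A^u)$ we have $\|\cdot\|_{2,u}\le\sqrt{3n}\,\|\cdot\|$. Thus $P$ is $n$-forcing.
\end{proof}

\subsection{Below the quadratic threshold}

\begin{proof}[Proof of Theorem~\ref{thresholds}(1)]
The growth of the example was computed in Section~\ref{construction}. Suppose instead that $A$ has subquadratic growth. Then $A$ has uniform property $\Gamma$ \cite[Theorem 1.1]{KT}, and so $A^u$ has complemented partitions of unity \cite[Theorem 4.6]{CETW}. Consequently $A^u$ has real rank zero \cite[Theorem A]{ET}, and projections $p,q$ over $A^u$ satisfy $p\precsim q$ whenever $\tau(p)\le\tau(q)$ for all $\tau\in T(A)$ \cite{CCEGSTW}.

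Let $\sigma$ be a quasitrace on $A^u$. By this comparison property, $\sigma$ defines a state on the subgroup of $\operatorname{Aff}T(A)$ generated by the functions $\tau\mapsto\tau(p)$. That state extends to $\operatorname{Aff}T(A)$ \cite{GH}, where it is evaluation at some $\tau\in T(A)$. So $\sigma$ and $\tau$ agree on projections, and hence on self-adjoint elements with finite spectrum. These are dense among the self-adjoint elements, and quasitraces are norm continuous \cite{BH}. Therefore $\sigma=\tau$.
\end{proof}

The same argument shows that the algebra of Theorem~\ref{main} does not have uniform property $\Gamma$, and that none of its AH presentations has subquadratic growth.

\section{The norm ultrapower}\label{ultrapower}

\begin{proof}[Proof of Theorem~\ref{thresholds}(2)]
\noindent{\bf Step 1: The example.}
Let $A$ be the limit of the slow system. It has the required growth, and it has uniform property $\Gamma$ by \cite[Theorem 1.1]{KT}. The sequence $(P_N)$ defines an admissible element of $M_5(A_\omega)$. By Lemma~\ref{criterion}, it suffices to show that this element is $n$-forcing for every $n$.

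Suppose that it is not $n$-forcing. Choose $i\ge n$ with $d_i\ge4n$. There are then $L\ge i$ and a matrix $T$ over $A$ with
\[
\big\|1-T^*(1_n\otimes(1-P_L))T\big\|<\tfrac12.
\]
After a small perturbation, $T$ is a matrix over $A_N$ for some $N\ge L$. Let $\B=\{b\}$ consist of one word of level $i$ at stage $N$. If $w$ has level $k$ and $\B_w\ne\varnothing$, then $k\ge i\ge n$, so
\[
5n\,r_k\,|\B_w|\le5k\,r_k=J_k.
\]
Since $i\le L$, the image of $P_L$ in $M_5(A_N)$ acts on the block $b$ as $z_b$. Proposition~\ref{propagate}, with $G=1-P_L$, now shows that the displayed norm is at least $\frac34$. This is a contradiction.

\medskip
\noindent{\bf Step 2: Linear growth.}
Suppose that $A$ has at most linear growth. Then $A$ has finite radius of comparison \cite[Section 5]{TomsCMP}. By Haagerup's theorem, this means that there is an integer $R$ such that $x\precsim y$ whenever $x,y$ are positive matrices over $A$ with $d_\tau(x)+R\le d_\tau(y)$ for all $\tau\in T(A)$.

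Fix $k\ge1$. Let $f_j$ equal $0$ on $[0,(j-1)/k]$ and $1$ on $[j/k,1]$, and be linear in between. For a positive contraction $c$ in a unital C$^*$-algebra put
\[
c^-=\bigoplus_{j=1}^k(c-j/k)_+,\qquad c^+=\bigoplus_{j=1}^kf_j(c).
\]
Then $c^+c^-=c^-$. Every quasitrace $\sigma$ is given on $C^*(1,c)$ by a probability measure, and so
\begin{equation}\label{steps}
k\sigma(c)-1\le d_\sigma(c^-)\le k\sigma(c)\le d_\sigma(c^+)\le k\sigma(c)+1.
\end{equation}

Let $a,b\in A_\omega$ be positive with norm at most $\frac12$. Lift them to sequences $(a_l)$ and $(b_l)$ with the same properties, and put
\[
x_l=(a_l+b_l)^-,\qquad y_l^\pm=a_l^\pm\oplus b_l^\pm\oplus1_{R+2}.
\]
Traces on $A$ are additive, so \eqref{steps} gives $d_\tau(x_l)+R\le d_\tau(y_l^-)$ for every $\tau\in T(A)$. Hence $x_l\precsim y_l^-$. There is then a contraction $w_l$ with $w_l^*w_l=(x_l-1/l)_+$ and with $w_lw_l^*$ in the hereditary subalgebra generated by $y_l^-$ \cite[Proposition 2.4]{Ror}. Since $y_l^+w_l=w_l$, we obtain
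\[
(a+b)^-\precsim a^+\oplus b^+\oplus1_{R+2}
\]
over $A_\omega$. For a quasitrace $\sigma$ on $A_\omega$, \eqref{steps} now yields
\[
k\sigma(a+b)\le k\sigma(a)+k\sigma(b)+R+5.
\]
The same argument gives $a^-\oplus b^-\precsim(a+b)^+\oplus1_{R+1}$, and so
\[
k\sigma(a)+k\sigma(b)\le k\sigma(a+b)+R+4.
\]
Divide by $k$ and let $k\to\infty$. Then $\sigma$ is additive on positive elements, and hence is a trace.
\end{proof}

\begin{thebibliography}{99}

\bibitem{APRT} R. Antoine, F. Perera, L. Robert and H. Thiel, \emph{Traces on ultrapowers of C$^*$-algebras}, J. Funct. Anal. \textbf{286} (2024), 110341.

\bibitem{BH} B. Blackadar and D. Handelman, \emph{Dimension functions and traces on C$^*$-algebras}, J. Funct. Anal. \textbf{45} (1982), 297--340.

\bibitem{CCEGSTW} J. Carri\'on, J. Castillejos, S. Evington, J. Gabe, C. Schafhauser, A. Tikuisis and S. White, \emph{Tracially complete C$^*$-algebras}, arXiv:2310.20594.

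\bibitem{CETW} J. Castillejos, S. Evington, A. Tikuisis and S. White, \emph{Uniform property $\Gamma$}, Int. Math. Res. Not. (2022), 9864--9908.

\bibitem{DD} J. Dixmier and A. Douady, \emph{Champs continus d'espaces hilbertiens et de C$^*$-alg\`ebres}, Bull. Soc. Math. France \textbf{91} (1963), 227--284.

\bibitem{ET} S. Evington and A. Tikuisis, \emph{The real and stable rank of tracially complete C$^*$-algebras}, arXiv:2604.24206.

\bibitem{GH} K. R. Goodearl and D. Handelman, \emph{Rank functions and $K_0$ of regular rings}, J. Pure Appl. Algebra \textbf{7} (1976), 195--216.

\bibitem{Haa} U. Haagerup, \emph{Quasitraces on exact C$^*$-algebras are traces}, C. R. Math. Acad. Sci. Soc. R. Can. \textbf{36} (2014), 67--92.

\bibitem{Har} J. Harris, \emph{Algebraic geometry: a first course}, Graduate Texts in Mathematics 133, Springer, 1992.

\bibitem{Kap} I. Kaplansky, \emph{Projections in Banach algebras}, Ann. of Math. \textbf{53} (1951), 235--249.

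\bibitem{KT} E. Kessinger and A. S. Toms, \emph{Subquadratic growth and uniform property $\Gamma$}, arXiv:2607.23817.

\bibitem{MvN} F. J. Murray and J. von Neumann, \emph{On rings of operators. II}, Trans. Amer. Math. Soc. \textbf{41} (1937), 208--248.

\bibitem{Expo} \emph{On the OpenAI resolution of the quasitrace problem for C$^*$-algebras}, arXiv:2612.08292.

\bibitem{OAI} OpenAI, \emph{A counterexample to Kaplansky's quasitrace conjecture and failure of tensor-product stable finiteness}, preprint, September 2026, github.com/openai/math.

\bibitem{OPR} E. Ortega, F. Perera and M. R{\o}rdam, \emph{The corona factorization property, stability, and the Cuntz semigroup of a C$^*$-algebra}, Int. Math. Res. Not. (2012), 34--66.

\bibitem{Rob} L. Robert, \emph{Nuclear dimension and sums of commutators}, Indiana Univ. Math. J. \textbf{64} (2015), 559--576.

\bibitem{Ror} M. R{\o}rdam, \emph{On the structure of simple C$^*$-algebras tensored with a UHF-algebra. II}, J. Funct. Anal. \textbf{107} (1992), 255--269.

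\bibitem{TomsCMP} A. S. Toms, \emph{Comparison theory and smooth minimal C$^*$-dynamics}, Comm. Math. Phys. \textbf{289} (2009), 401--433.

\bibitem{Toms} A. S. Toms, \emph{Schubert calculus and uniform property $\Gamma$}, arXiv:2606.12188.

\bibitem{Vil1} J. Villadsen, \emph{Simple C$^*$-algebras with perforation}, J. Funct. Anal. \textbf{154} (1998), 110--116.

\bibitem{Vil2} J. Villadsen, \emph{On the stable rank of simple C$^*$-algebras}, J. Amer. Math. Soc. \textbf{12} (1999), 1091--1102.

\end{thebibliography}

\end{document}
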